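\documentclass{amsart}
\usepackage{amssymb,enumerate,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fpl}{(-\Delta)^s_p}
\DeclareMathOperator{\dist}{dist}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{co}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic discreteness and global bifurcation]
{Discrete spectrum and global bifurcation from every eigenvalue for the
fractional $p$-Laplacian with a generic weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $p>2$, $0<s<1$ and almost every weight $h$, the eigenvalues of
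\[
\fpl u=\lambda h(x)|u|^{p-2}u \quad\text{in }\Omega,\qquad
u=0\quad\text{in }\R^n\setminus\Omega
\]
form a discrete set and are all simple, and that a global branch of solutions of
the perturbed equation bifurcates from each of them. Here $\Omega$ is any bounded
Lipschitz domain, ``almost every'' is meant in the sense of prevalence, and all
eigenvalues are counted, variational or not. The proof rests on the fact that a
rough weight counteracts the degeneracy of the operator. This gives a
finite-dimensional Lipschitz parametrization of the eigenfunctions, from which we
compute the jumps of the Leray--Schauder degree. An existence theorem is obtained
as an application.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the higher eigenvalues of the fractional $p$-Laplacian
\[
\fpl u(x)=2\,\mathrm{P.V.}\int_{\R^n}
\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy
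\]
and the branches of solutions that they generate. Given a bounded Lipschitz domain
$\Omega\subset\R^n$ and a weight $h\in L^\infty(\Omega)$, we consider the
eigenvalue problem
\begin{equation}\label{eq:eig}
\begin{cases}
\fpl u=\lambda h(x)|u|^{p-2}u&\text{in }\Omega,\\
u=0&\text{in }\R^n\setminus\Omega,
\end{cases}
\end{equation}
and its perturbation
\begin{equation}\label{eq:bif}
\begin{cases}
\fpl u=\lambda h(x)|u|^{p-2}u+f(x,u,\lambda)&\text{in }\Omega,\\
u=0&\text{in }\R^n\setminus\Omega.
\end{cases}
\end{equation}

For $p=2$ the picture is classical. The spectrum is discrete, and by Rabinowitz's
theorem \cite{Ra} a global branch starts at each eigenvalue of odd multiplicity.
Moreover, simplicity of all eigenvalues is a generic property; see \cite{Al,Uh}
for differential operators and \cite{FGMP} for the fractional Laplacian.

For $p\ne2$ the theory is well developed at the bottom of the spectrum. The first
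eigenvalue is simple and isolated, and there is a well defined second eigenvalue
\cite{BP,DQ,FP,LL}. Global bifurcation from the first eigenvalue is due to del Pino
and Man\'asevich \cite{dPM} for the $p$-Laplacian, and to Del Pezzo and Quaas
\cite{DQ} for the fractional operator. The latter paper is our starting point.
Singular weights are treated in \cite{HS}.

Much less is known higher up. Minimax methods produce an unbounded sequence of
eigenvalues \cite{HPSS,IS} and, for suitable non-linearities, solutions for
$\lambda$ near them \cite{PSY}. They do not describe the whole spectrum. Indeed,
Bobkov \cite{Bo} has recently found eigenvalues of the $p$-Laplacian on rectangles
that lie outside the minimax sequence. Even countability of the spectrum is listed
as an open problem in \cite{GS}; for finite graphs see \cite{Co}. This is the
obstacle to extending \cite{DQ}, because the Leray--Schauder degree is defined only
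in the gaps of the spectrum. For radial solutions of the local problem it can be
overcome by ordinary differential equations \cite{dPM}. We know of no earlier
result giving, for some $p\neq 2$, a single domain and positive weight for which
the spectrum of \eqref{eq:eig} is discrete.

We prove that for $p>2$ the linear picture holds for almost every weight.

The usual route to such a statement, the Sard--Smale theorem, is not available.
The linearization at an eigenfunction $u$ has the kernel
$|u(x)-u(y)|^{p-2}|x-y|^{-n-sp}$, so its domain depends on $u$. Where $u$ is too
regular or too flat, this kernel is integrable, and the right-hand side of
\eqref{eq:eig} is no longer a compact perturbation. Our main observation is that a
weight which oscillates at all points forces \emph{every} eigenfunction to
oscillate wherever it does not vanish, and that this restores compactness. Near the
zeros of $u$ and near $\partial\Omega$, the long-range part of the kernel is
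enough. It follows that nearby solutions are determined by the weight and finitely
many moments of $|u|^p$. We obtain Lipschitz charts for the set of solutions, and
the area formula takes the place of Sard's theorem.

Some of the ingredients have well-known ancestors. In the local case, a
non-vanishing right-hand side is used in \cite{DS} to control the degeneracy of the
linearized operator. Generic finiteness of the solution set of a smooth non-linear
problem appears in \cite{FT}. Our charts are a variant of Minty's parametrization
of monotone graphs \cite{Mi}, which is used for generic non-degeneracy in
finite-dimensional optimization in \cite{DL}.

We write $X=\widetilde W^{s,p}(\Omega)$ for the energy space, $\RR$ for the inverse
of $\fpl\colon X\to X^*$, and $\sigma(h)$ for the set of all real eigenvalues of
\eqref{eq:eig}. For $\lambda\notin\sigma(h)$ we set
\[
d(\lambda,h)=\deg\bigl(u\mapsto u-\RR(\lambda h|u|^{p-2}u),\ \{\|u\|<1\},\ 0\bigr).
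\]
Our main result is the following.

\begin{teo}\label{teo:main}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, $s\in(0,1)$ and
$p\in(2,\infty)$. There is a compactly supported Borel probability measure on
$C(\overline\Omega)$ such that, for every $h_0\in L^\infty(\Omega)$ and almost
every $\xi$, the weight $h=h_0+\xi$ has the following properties.
\begin{enumerate}[\rm(G1)]
\item Every bounded interval contains only finitely many points of $\sigma(h)$.
\item Every eigenvalue is simple: any two of its eigenfunctions are proportional.
\item The function $d(\cdot,h)$ jumps by $2$ or by $-2$ at every eigenvalue.
\end{enumerate}
\end{teo}

In the language of \cite{HSY}, the weights satisfying (G1)--(G3) are prevalent in
$C(\overline\Omega)$ and in $L^\infty(\Omega)$. They are dense in both spaces,
since the theorem can be applied to $h_0/\varepsilon$ and the three properties are
unchanged when $h$ is multiplied by $\varepsilon>0$. The measure is the law of an
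explicit random series with H\"older continuous sum, so there are H\"older
continuous examples as close to the constant $1$ as we wish. If $h$ satisfies
(G1)--(G3) and is positive on a set of positive measure, its positive eigenvalues
form a sequence $\lambda_1<\lambda_2<\cdots\to\infty$, which contains the minimax
eigenvalues.

For the bifurcation theorem, let $p_s^\star=np/(n-sp)$ if $sp<n$ and
$p_s^\star=\infty$ otherwise. We require of $f\colon\Omega\times\R\times\R\to\R$
that
\begin{enumerate}[\rm(F1)]
\item $f(x,\tau,\lambda)$ is measurable in $x$ and continuous in $(\tau,\lambda)$;
\item $f(x,\tau,\lambda)=o(|\tau|^{p-1})$ as $\tau\to0$;
\item $|f(x,\tau,\lambda)|\le C(1+|\tau|^{q-1})$ for some $q\in(p,p_s^\star)$.
\end{enumerate}
Conditions (F2) and (F3) are uniform in $x$ and locally uniform in $\lambda$. Let
$\mathcal S$ be the closure in $\R\times X$ of the set of weak solutions
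$(\lambda,u)$ of \eqref{eq:bif} with $u\ne0$.

\begin{teo}\label{teo:bif}
Let $\Omega,s,p$ be as in Theorem \ref{teo:main}, let $h$ satisfy {\rm(G1)--(G3)}
and let $f$ satisfy {\rm(F1)--(F3)}. Then $(\lambda,0)\in\mathcal S$ if and only if
$\lambda\in\sigma(h)$. For every $\lambda\in\sigma(h)$, the component of
$\mathcal S$ through $(\lambda,0)$ is unbounded or contains a point $(\mu,0)$ with
$\mu\in\sigma(h)\setminus\{\lambda\}$.
\end{teo}

In \cite{DQ} a solution is found for non-linearities that cross the first
eigenvalue. We can now cross any eigenvalue.

\begin{teo}\label{teo:app}
Let $\Omega,s,p,h$ be as in Theorem \ref{teo:bif}. Let $\varphi\colon\R\to\R$ be
continuous, and assume that
\[
\lambda_0=\lim_{\tau\to0}\frac{\varphi(\tau)}{|\tau|^{p-2}\tau},\qquad
\lambda_\infty=\lim_{|\tau|\to\infty}\frac{\varphi(\tau)}{|\tau|^{p-2}\tau}
\]
exist in $\R\setminus\sigma(h)$. If the number of eigenvalues between $\lambda_0$
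and $\lambda_\infty$ is odd, then $\fpl u=h(x)\varphi(u)$ has a weak solution
$u\in X\setminus\{0\}$.
\end{teo}

The hypotheses $p>2$ and $s<1$ are both used in the proof. We make no claim for
$1<p<2$, for the local operator, or for a prescribed weight such as $h\equiv1$. For
weights that are generic in the sense of Baire we obtain a weaker conclusion,
Corollary \ref{co:baire}.

Section \ref{sec:pre} contains a weighted Poincar\'e inequality and the facts on the
degree that we need. In Section \ref{sec:dir} we show how regularity of a solution
at a point passes to the weight. Theorem \ref{teo:main} is proved in Section
\ref{sec:eig}, Theorem \ref{teo:bif} in Section \ref{sec:bif}, and Theorem
\ref{teo:app} in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

From now on $\Omega$, $s$ and $p>2$ are as in Theorem \ref{teo:main}. Functions on
$\Omega$ are extended by zero, and $\|\cdot\|_q$ is the norm of $L^q$. We put
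\begin{gather*}
J(\tau)=|\tau|^{p-2}\tau,\qquad \delta u(x,y)=u(x)-u(y),\\
K(z)=|z|^{-n-sp},\qquad K_\rho=\min\{K,\rho^{-n-sp}\}.
\end{gather*}
In double integrals the kernel is evaluated at $x-y$, and the domain is
$\R^n\times\R^n$ unless another is shown.

\subsection{Fractional Sobolev spaces}
The space $X$ consists of the functions of $W^{s,p}(\R^n)$ that vanish a.e.\ outside
$\Omega$, with the norm $\|u\|^p=\iint|\delta u|^pK$. It is separable and
reflexive, and it embeds compactly in $L^q(\Omega)$ for $1\le q<p_s^\star$; see
\cite[Section 2]{DQ}. Set
\[
\HH(u,v)=\iint J(\delta u)\,\delta v\,K,\qquad
\DD(u,v)=\HH(u,u-v)-\HH(v,u-v).
\]
For $u\in L^\infty(\Omega)$ and $\rho>0$ we also define
\[
\EE_{u,\rho}(w)=\iint|\delta u|^{p-2}|\delta w|^2K_\rho .
\]
Since $K_\rho$ is integrable, this is a bounded quadratic form on $L^2(\Omega)$. It
depends continuously, in operator norm, on $u\in L^\infty(\Omega)$. The elementary
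inequality
\begin{equation}\label{eq:elem}
(J(a)-J(b))(a-b)\ge\max\Bigl\{2^{2-p}|a-b|^p,\ \tfrac12|a|^{p-2}(a-b)^2\Bigr\}
\end{equation}
gives
\begin{equation}\label{eq:mono}
\DD(u,v)\ge2^{2-p}\|u-v\|^p,\qquad \DD(u,v)\ge\tfrac12\EE_{u,\rho}(u-v).
\end{equation}

The weight $|\delta u|^{p-2}$ may vanish on most of $B\times B$, where $B$ is a
ball. The next lemma shows that a Poincar\'e inequality nevertheless holds in terms
of its mean
\[
\omega_u(B)=\fint_B\fint_B|\delta u|^{p-2}\,dx\,dy .
\]

\begin{lem}\label{lem:poinc}
There is $c_1=c_1(n,s,p)>0$ such that, if $u$ is bounded, $B$ is a ball of radius
$r\ge\rho$, and $w\in L^2(B)$ has mean $w_B$, then
\[
c_1r^{-sp}\omega_u(B)\int_B|w-w_B|^2\le
\iint_{B\times B}|\delta u|^{p-2}|\delta w|^2K_\rho .
\]
\end{lem}

\begin{proof}
Let $k=|\delta u|^{p-2}$ and $I=\fint_B\fint_Bk|\delta w|^2$. With
$c_p=\max\{1,2^{p-3}\}$ we have
\begin{equation}\label{eq:tri}
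k(x,y)\le c_p\bigl(k(x,z)+k(y,z)\bigr).
\end{equation}
Averaging shows that $\omega_u(B)\le2c_p\fint_Bk(x,y)\,dy$ for every $x$.

Subtract a median from $w$. Then $v=w^+$ vanishes on a set $Z\subset B$ with
$|Z|\ge|B|/2$. For $z\in Z$, \eqref{eq:tri} yields
\[
k(x,y)\min\{v(x),v(y)\}^2\le
c_p\bigl(k(x,z)|\delta w(x,z)|^2+k(y,z)|\delta w(y,z)|^2\bigr).
\]
Averaging over $B\times B\times Z$, we see that the mean of the left side is at
most $4c_pI$. Since $v(x)^2\le2|\delta w(x,y)|^2+2\min\{v(x),v(y)\}^2$,
\[
\omega_u(B)\fint_Bv^2\le2c_p\fint_B\fint_Bk(x,y)v(x)^2\,dx\,dy\le2c_p(2+8c_p)I .
\]
The same holds for $w^-$. To conclude, use $\int_B|w-w_B|^2\le\int_Bw^2$ and
$K_\rho\ge(2r)^{-n-sp}$ on $B\times B$.
\end{proof}

\subsection{Leray--Schauder degree}
We use the standard properties of the degree, including the formulas for Cartesian
products and for compositions \cite{De}. The index of an isolated zero is the
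degree on a small ball around it. In this subsection $T\colon\R\times X\to X$ is
completely continuous and $T(\lambda,0)=0$. The first statement is Ize's
complementing device \cite{Iz}.

\begin{lem}\label{lem:ize}
Suppose that $T$ is homogeneous of degree one in $u$, that $\lambda_-<\lambda_+$,
and that $T(\lambda_\pm,\cdot)$ have no non-zero fixed point. Let $d_\pm$ be the
index of $I-T(\lambda_\pm,\cdot)$ at $0$. For $\nu>0$ put
$\Gamma(u,\lambda)=(u-T(\lambda,u),\|u\|-\nu)$. Then
\[
\deg\bigl(\Gamma,\{\|u\|<2\nu\}\times(\lambda_-,\lambda_+),0\bigr)=d_--d_+ .
\]
\end{lem}

\begin{proof}
By compactness we may enlarge the interval slightly without adding non-zero fixed
points. At a boundary point of the enlarged cylinder where $u=T(\lambda,u)$, the
numbers $\|u\|-\nu$ and $(\lambda-\lambda_-)(\lambda_+-\lambda)$ are both positive
or both negative. So a linear homotopy replaces the first by the second. The new
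map vanishes only at $(0,\lambda_-)$ and $(0,\lambda_+)$, with indices $d_-$ and
$-d_+$.
\end{proof}

The second is Rabinowitz's theorem \cite{Ra}, in the form given in
\cite[Chapter 2]{LS}.

\begin{teo}\label{teo:rab}
Let $S$ be the closure of $\{(\lambda,u):u=T(\lambda,u)\ne0\}$, and let
$L=[\lambda_-,\lambda_+]\times\{0\}$. Suppose that $(\lambda_\pm,0)\notin S$ and
that the maps $I-T(\lambda_\pm,\cdot)$ have different indices at $0$. Then the
component of $S\cup L$ containing $L$ is unbounded or meets
$(\R\times\{0\})\setminus L$.
\end{teo}

\section{The Dirichlet problem}\label{sec:dir}

For $F\in X^*$, a weak solution of $\fpl u=F$ is a function $u\in X$ with
$\HH(u,v)=\langle F,v\rangle$ for all $v\in X$. By strict convexity there is
exactly one, denoted by $\RR(F)$. By \eqref{eq:mono}, $\RR\colon X^*\to X$ is
continuous. It is odd and positively homogeneous of degree $1/(p-1)$. We recall two
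standard bounds.

\begin{lem}\label{lem:linf}
\begin{enumerate}[\rm(i)]
\item If $u=\RR(F)$ with $|F|\le A(1+|u|^{p-1})$ and $\|u\|\le A$, then
$\|u\|_\infty\le C(A,\Omega,s,p)$.
\item There is $q_0<\infty$ such that
$\|\RR(F)-\RR(G)\|_\infty^{p-1}\le C\|F-G\|_{q_0}$ for all
$F,G\in L^\infty(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\bar p\in(p,p_s^\star)$. Let $w=\RR(F)-\RR(G)$ and, for $k\ge0$, let
$w_k=(w-k)^+$ and $a_k=|\{w>k\}|$. Testing with $w_k$, and using \eqref{eq:elem} and
the Sobolev inequality, we get $\|w_k\|_{\bar p}^p\le C\int|F-G|w_k$. In case (ii)
this gives, for $l>k$,
\[
a_l\le\Bigl(\frac{C\|F-G\|_{q_0}^{1/(p-1)}}{l-k}\Bigr)^{\bar p}
a_k^{(\bar p-1-\bar p/q_0)/(p-1)} .
\]
The last exponent exceeds $1$ for large $q_0$, and Stampacchia's iteration applies.

In case (i) take $G=0$. For $k\ge1$,
\[
\|w_k\|_{\bar p}^p\le Ca_k^{1-p/\bar p}\|w_k\|_{\bar p}^p
+Ck^{p-1}a_k^{1-1/\bar p}\|w_k\|_{\bar p},\qquad a_k\le Ck^{-p}.
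\]
For $k\ge k_1$ with $k_1$ large, the first term is absorbed. Thus
$a_l\le(Ck_1/(l-k))^{\bar p}a_k^{(\bar p-1)/(p-1)}$ for $k_1\le k<l\le2k_1$, and
iteration gives $a_{2k_1}=0$ if $k_1$ is large enough. In both cases $-w$ is
treated in the same way.
\end{proof}

The only deeper regularity result that we use is \cite[Theorem 1.4]{BLS}.

\begin{teo}\label{teo:bls}
If $F\in L^\infty(\Omega)$, then $\RR(F)\in C^{0,\alpha}_{\rm loc}(\Omega)$ for
every $0<\alpha<\min\{1,sp/(p-1)\}$.
\end{teo}

Let $\mathcal T$ be the set of $\phi\in C_0^\infty(B_1)$ with $\int\phi=0$ and
$\|\nabla\phi\|_\infty\le1$. We measure the oscillation of $g\in L^\infty(\Omega)$
on a ball $B_r(x_0)\subset\Omega$ by
\[
N_g(x_0,r)=\sup_{\phi\in\mathcal T}\Bigl|\int g(x_0+ry)\phi(y)\,dy\Bigr| .
\]

\begin{lem}\label{lem:soft}
There is $\gamma=\gamma(s,p)\in(0,1)$ with the following property. Let
$g\in L^\infty(\Omega)$, let $u\in X$ be a weak solution of $\fpl u=gJ(u)$, and let
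$x_0\in\Omega$ satisfy $u(x_0)\ne0$. Assume that either
\begin{enumerate}[\rm(a)]
\item $\omega_u(B_r(x_0))=O(r^{sp})$ as $r\to0$, or
\item $u$ is $C^1$ near $x_0$ and $|\nabla u(x)-\nabla u(x_0)|=O(|x-x_0|)$.
\end{enumerate}
Then $N_g(x_0,r)=O(r^\gamma)$ as $r\to0$.
\end{lem}

\begin{proof}
Take $x_0=0$. Since $\alpha_0=sp/(p-1)<2$, we can fix $\alpha=\alpha(s,p)$ with
\[
\alpha_0/2<\alpha<\min\{1,\alpha_0\}.
\]
By Lemma \ref{lem:linf} and Theorem \ref{teo:bls}, the function $v=u-u(0)$ is bounded
and satisfies $|v(x)|\le C|x|^\alpha$ in $\R^n$. For $\phi\in\mathcal T$ let
$\phi_r=r^{-n}\phi(\cdot/r)$. The equation gives
\[
\HH(u,\phi_r)=J(u(0))\int g\phi_r+O(r^\alpha).
\]
So it is enough to bound $\HH(u,\phi_r)$, uniformly in $\phi$, by a positive power
of $r$ whose exponent depends only on $s$ and $p$.

\medskip
\noindent{\it Case} (a). Choose $c_r\in u(B_r)$ with
$\fint_{B_r}|u-c_r|^{p-2}\le\omega_u(B_r)$. Then
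$|c_r-c_{r/2}|\le Cr^{sp/(p-2)}$ and $c_r\to u(0)$. Hence
$|c_r-u(0)|\le Cr^{sp/(p-2)}$. It follows that, for $r\le1$,
\begin{equation}\label{eq:avg}
\fint_{B_r}|v|^{p-2+j}\le Cr^{sp+j\alpha}\quad(j=0,1,2),\qquad
\fint_{B_r}|v|\le Cr^{\alpha_1},
\end{equation}
where $\alpha_1=sp/\max\{1,p-2\}>\alpha_0$. For the last bound we used the
boundedness of $v$ if $p\le3$, and H\"older's inequality if $p>3$. Summing over
dyadic annuli we find, for small $r$,
\begin{equation}\label{eq:tails}
\begin{gathered}
\int_{\R^n}|v|^{p-1}K\le C,\qquad
\int_{|y|>r}|v|^{p-2}K\le C|\log r|,\\
\int_{|y|>r}|v(y)|^{p-1}\frac{K(y)}{|y|}\,dy\le Cr^{\alpha-1}.
\end{gathered}
\end{equation}

We next use the Caccioppoli argument, as in \cite{DKP}. Test the equation with
$v\zeta^p$, where $\zeta\in C_0^\infty(B_{3r})$, $0\le\zeta\le1$, $\zeta=1$ on
$B_{2r}$ and $|\nabla\zeta|\le C/r$. On $B_{4r}\times B_{4r}$, Young's inequality
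gives
\[
J(\delta v)\,\delta(v\zeta^p)\ge\tfrac12|\delta v|^p\max\{\zeta(x),\zeta(y)\}^p
-C\bigl(|v(x)|^p+|v(y)|^p\bigr)|\delta\zeta|^p .
\]
For $y\notin B_{4r}$ we use $J(v(x)-v(y))v(x)\ge-|v(y)|^{p-1}|v(x)|$. Together with
\eqref{eq:avg} and \eqref{eq:tails}, this yields
\[
\iint_{B_{2r}\times B_{2r}}|\delta v|^pK\le
Cr^{-sp}\int_{B_{4r}}|v|^p+C\int_{B_{4r}}|v|\le Cr^{n+\alpha_2},
\]
where $\alpha_2=\min\{2\alpha,\alpha_1\}>\alpha_0$. Since
$\|\phi_r\|\le Cr^{n/p-n-s}$, H\"older's inequality shows that
$B_{2r}\times B_{2r}$ contributes at most $Cr^{(\alpha_2-\alpha_0)(p-1)/p}$ to
$|\HH(u,\phi_r)|$.

As $\phi_r$ has mean zero, the rest of $\HH(u,\phi_r)$ equals $2\int\phi_rW$, with
\[
W(x)=\int_{|y|>2r}\bigl[J(v(x)-v(y))K(x-y)-J(-v(y))K(y)\bigr]\,dy .
\]
For $x\in B_r$, \eqref{eq:tails} gives
\begin{align*}
|W(x)|&\le C\int_{|y|>2r}\Bigl(|v(x)||v(y)|^{p-2}+|v(x)|^{p-1}
+\frac r{|y|}|v(y)|^{p-1}\Bigr)K(y)\,dy\\
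&\le Cr^\alpha|\log r|+Cr^{-sp}|v(x)|^{p-1}.
\end{align*}
By \eqref{eq:avg}, $|\int\phi_rW|\le Cr^\alpha|\log r|$.

\medskip
\noindent{\it Case} (b). Let $R=r^{1/(p+1)}$ and write $K=K_R+(K-K_R)$. The kernel
$K_R$ contributes $2\int\phi_r(W-W(0))$, where now
$W(x)=\int J(u(x)-u(y))K_R(x-y)\,dy$. For $x\in B_r$,
\[
|W(x)-W(0)|\le Cr\bigl(\|K_R\|_1+\|\nabla K_R\|_1\bigr)\le CrR^{-1-sp}=CR^{p-sp}.
\]

The kernel $K-K_R$ vanishes outside $B_R$. Put $z=x-y$. Integrating first in $y$
for fixed $z$, we get
\[
\iint J(\nabla u(0)\cdot z)\,\delta\phi_r\,(K-K_R)=0 .
\]
If $\delta\phi_r\ne0$ and $|z|<R$, then $x,y\in B_{r+|z|}$, and (b) implies
\[
|J(\delta u)-J(\nabla u(0)\cdot z)|\le C(r+|z|)|z|^{p-1}.
\]
Moreover $\int|\phi_r(y+z)-\phi_r(y)|\,dy\le C\min\{1,|z|/r\}$. So the contribution
of $K-K_R$ is at most $C\int_{B_R}|z|^pK(z)\,dz=CR^{p-sp}$ in absolute value.
\end{proof}

We fix this $\gamma$ for the rest of the paper.

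\begin{de}
A function $g\in L^\infty(\Omega)$ is \emph{rough} if
\[
\limsup_{r\to0}r^{-\gamma}N_g(x_0,r)=\infty\quad\text{for every }x_0\in\Omega .
\]
\end{de}

Thus, when $g$ is rough, neither (a) nor (b) can hold at a point where $u\neq0$.

\section{The eigenvalue problem with weight}\label{sec:eig}

Let $\Sigma(h)$ be the set of weak solutions $(\lambda,u)$ of \eqref{eq:eig} with
$\|u\|=1$. For such a pair
\begin{equation}\label{eq:norm}
\lambda\int h|u|^p=1,
\end{equation}
and in particular $\lambda\ne0$.

\begin{lem}\label{lem:comp}
Let $h_k\to h$ in $L^\infty(\Omega)$, and let $(\lambda_k,u_k)\in\Sigma(h_k)$ with
$\lambda_k$ bounded. Then a subsequence converges in
$\R\times(X\cap L^\infty(\Omega))$ to a point of $\Sigma(h)$.
\end{lem}

\begin{proof}
Along a subsequence, $\lambda_k$ converges and $u_k$ converges in $L^p$. By Lemma
\ref{lem:linf}(i) the $u_k$ are uniformly bounded, so $\lambda_kh_kJ(u_k)$ converges
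in $L^q$ for every finite $q$. Now apply the continuity of $\RR$ and Lemma
\ref{lem:linf}(ii).
\end{proof}

Consequently $\{(\lambda,h):\lambda\notin\sigma(h)\}$ is open in
$\R\times L^\infty(\Omega)$. By homotopy invariance, $d$ is locally constant on this
set.

\subsection{The random weight}
Fix a non-negative $\psi\in C_0^\infty((0,1)^n)$ with $\int\psi=1$. To each dyadic
cube $Q=2^{-j}(k+[0,1)^n)$ of generation $j\ge0$ that meets $\Omega$ we attach
$\psi_Q(x)=\psi(2^jx-k)$. Let $e_1,e_2,\dots$ be a list of the functions
$2^{-j\gamma/2}\psi_Q$. Their span is dense in $L^2(\Omega)$, because a function
orthogonal to all of them vanishes at its Lebesgue points.

Let $\PP$ be the product of the uniform probability measures on the compact space
$[-1,1]^\N$, and put
\[
\xi_t=\sum_{i\ge1}t_ie_i,\qquad t\in[-1,1]^\N .
\]
The terms of one generation have disjoint supports. Hence the series converges
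uniformly in $t$, in every H\"older norm of exponent less than $\gamma/2$, and
$t\mapsto\xi_t$ is continuous. The measure in Theorem \ref{teo:main} is the law of
$\xi_t$. We fix $h_0\in L^\infty(\Omega)$ and write $h_t=h_0+\xi_t$.

The next proof adapts the argument of \cite{DEK} for the nowhere differentiability
of Brownian motion.

\begin{lem}\label{lem:rough}
For $\PP$-almost every $t$, the weight $h_t$ is rough.
\end{lem}

\begin{proof}
Fix an integer $k>2n/\gamma$. A \emph{row} of generation $j$ is a family
$Q_0,\dots,Q_k\subset\Omega$ of cubes of that generation which are consecutive in the
first coordinate direction. For a cube $Q\subset\Omega$ of generation $j$ put
$m_Q=2^{jn}\int h_t\psi_Q$. For $M\in\N$, let $E_{j,M}$ be the event that some row of
generation $j$ satisfies
\[
|m_{Q_l}-m_{Q_0}|\le M2^{-j\gamma},\qquad l=1,\dots,k .
\]
If $t_Q$ is the coordinate attached to $Q$, then
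$m_Q-2^{-j\gamma/2}\|\psi\|_2^2\,t_Q$ depends only on coordinates of the other
generations. Conditioning on these and on $t_{Q_0}$, and summing over the rows, we
obtain
\[
\PP(E_{j,M})\le C2^{jn}\bigl(CM2^{-j\gamma/2}\bigr)^k\to0\quad\text{as }j\to\infty .
\]
So $\bigcup_M\liminf_jE_{j,M}$ is a null set.

Suppose that $h_t$ is not rough, so that $N_{h_t}(x_0,r)=O(r^\gamma)$ at some
$x_0\in\Omega$. For large $j$ take the row with $x_0\in Q_0$. It lies in $B_r(x_0)$
for $r=(k+2)\sqrt n\,2^{-j}$. Each $\psi_{Q_l}-\psi_{Q_0}$ has mean zero, and
therefore $|m_{Q_l}-m_{Q_0}|\le CN_{h_t}(x_0,r)$ with $C$ independent of $j$. Thus
$t$ belongs to the null set above.
\end{proof}

\subsection{Eigenfunctions of rough weights}
The following notion replaces the Fredholm property of the linearized problem.

\begin{de}
A pair $(u,g)\in L^\infty(\Omega)\times L^\infty(\Omega)$ is \emph{$m$-coercive} if
there are $\rho,\kappa,c>0$ such that, for all $w\in L^2(\Omega)$,
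\begin{equation}\label{eq:coer}
\frac12\EE_{u,\rho}(w)-(p-1)\int g|u|^{p-2}w^2
+\kappa\sum_{i=1}^m\Bigl(\int e_iJ(u)w\Bigr)^2\ge c\|w\|_2^2 .
\end{equation}
\end{de}

This condition is open in $L^\infty\times L^\infty$. It is preserved when $m$ is
increased and when $u$ is multiplied by a non-zero constant.

\begin{pro}\label{pro:coer}
Let $g$ be rough and let $u\in X\setminus\{0\}$ be a weak solution of
$\fpl u=gJ(u)$. Then $(u,g)$ is $m$-coercive for some $m$.
\end{pro}

\begin{proof}
Take a ball $B\supset\Omega$ of radius at least $1$ with $|B|\ge2|\Omega|$. Then
$\omega_u(B)>0$, and $\int_B|w-w_B|^2\ge\frac12\|w\|_2^2$ for $w\in L^2(\Omega)$. By
Lemma \ref{lem:poinc} there is $c_0>0$ such that
\begin{equation}\label{eq:c0}
\EE_{u,\rho}(w)\ge c_0\|w\|_2^2\qquad\text{for all }\rho\le1 .
\end{equation}
Let $V=(p-1)|g||u|^{p-2}$. It is therefore enough to find $\rho\le1$, $\kappa$ and
$m$ with
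\begin{equation}\label{eq:goal}
\int Vw^2\le\frac14\EE_{u,\rho}(w)+\kappa\sum_{i=1}^m\Bigl(\int e_iJ(u)w\Bigr)^2 .
\end{equation}

\noindent{\it Step 1. Near the zeros and near the boundary.} Let
$0<\rho\le\tau<1$. Since $p>2$, \eqref{eq:c0} gives
\[
\int_{\{|u|<\tau\}}Vw^2\le C\tau^{p-2}\EE_{u,\rho}(w).
\]
If $\dist(x,\partial\Omega)<\tau$, then $|B_{2\tau}(x)\setminus\Omega|\ge c\tau^n$,
because $\Omega$ is Lipschitz. Hence
$\int_{\R^n\setminus\Omega}K_\rho(x-y)\,dy\ge c\tau^{-sp}$. Keeping in
$\EE_{u,\rho}$ only the pairs with $y\notin\Omega$, we get
\[
\int_{\{\dist(\cdot,\partial\Omega)<\tau\}}Vw^2\le C\tau^{sp}\EE_{u,\rho}(w).
\]
Fix $\tau$ so small that these two integrals add up to at most
$\frac18\EE_{u,\rho}(w)$.

\medskip
\noindent{\it Step 2. The remaining set.} The set
\[
\mathcal C=\{x\in\Omega:|u(x)|\ge\tau,\ \dist(x,\partial\Omega)\ge\tau\}
\]
is compact. Let $M>0$. By Lemma \ref{lem:soft}(a) and the roughness of $g$, every
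point of $\mathcal C$ is the center of an open ball $B\subset\{|u|>\tau/2\}$ whose
radius $r$ satisfies $r^{-sp}\omega_u(B)\ge M$. By Besicovitch's covering theorem
and compactness, finitely many of these balls, say $B^1,\dots,B^N$, cover
$\mathcal C$ with overlap bounded by a dimensional constant $b_n$. Let $\rho$ be
smaller than $\tau$ and than all their radii. Lemma \ref{lem:poinc} gives
\[
\int_{\mathcal C}Vw^2\le\frac{b_n\|V\|_\infty}{c_1M}\,\EE_{u,\rho}(w)
+\|V\|_\infty\sum_{j=1}^N\frac1{|B^j|}\Bigl(\int_{B^j}w\Bigr)^2 .
\]
We choose $M$ so that the first coefficient is at most $1/16$.

Finally, the functions $\mathbf 1_{B^j}/J(u)$ are bounded. Given $\varepsilon>0$,
there are therefore $m$ and linear combinations $\chi_j$ of $e_1,\dots,e_m$ with
$\|\mathbf 1_{B^j}-\chi_jJ(u)\|_2\le\varepsilon$. Then
\[
\Bigl(\int_{B^j}w\Bigr)^2\le2\varepsilon^2\|w\|_2^2
+C_\varepsilon\sum_{i=1}^m\Bigl(\int e_iJ(u)w\Bigr)^2 .
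\]
For small $\varepsilon$, by \eqref{eq:c0}, the terms with $\varepsilon^2$ contribute
at most $\frac1{16}\EE_{u,\rho}(w)$. This proves \eqref{eq:goal}.
\end{proof}

To first order, a change of the weight moves an eigenvalue by an amount that depends
only on $|u|$. To prove simplicity we must therefore recover $u$ from its modulus.

\begin{pro}\label{pro:mod}
Let $g$ be rough, and let $u,v\in X$ be two weak solutions of $\fpl u=gJ(u)$ with
$|u|=|v|$. Then $v=u$ or $v=-u$.
\end{pro}

\begin{proof}
Suppose that the open sets $A^\pm=\{x\in\Omega:\pm u(x)v(x)>0\}$ are both non-empty.
For $x\in A^+$ and $\tau\in\R$ define
\[
\Psi(x,\tau)=\int_{A^-}\bigl[J(\tau+u(y))-J(\tau-u(y))\bigr]K(x-y)\,dy .
\]
All the functions $\partial_x^\beta\Psi$ are $C^1$ on $A^+\times\R$. We have $v=-u$
on $A^-$ and $v=u$ elsewhere. Testing both equations with a function in
$C_0^\infty(A^+)$ and subtracting, we obtain
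\begin{equation}\label{eq:psi}
\Psi(x,u(x))=0\qquad\text{for all }x\in A^+ .
\end{equation}
We shall deduce that condition (b) of Lemma \ref{lem:soft} holds at some point of
$A^+$, which contradicts the roughness of $g$.

\medskip
\noindent{\it Step 1. At no point $(x,\tau)$ do all the $\partial_x^\beta\Psi$
vanish.} This is the classical uniqueness argument for Riesz potentials. Let
$\mathcal V$ be the span of $K$ and its derivatives, and let $b=n+sp$. From
$\Delta|z|^{-a}=a(a+2-n)|z|^{-a-2}$ we see that $|z|^{-b-2j}\in\mathcal V$ for all
$j\ge0$. Differentiating, and using induction on $|\beta|$, we get
$z^\beta|z|^{-b-2j}\in\mathcal V$ whenever $j\ge|\beta|$. So $\mathcal V$ contains
$K(z)P(z/|z|^2)$ for every polynomial $P$. By the Stone--Weierstrass theorem,
$\mathcal V$ is dense in the continuous functions on the compact set
$x-\overline{A^-}$, which does not contain the origin. The claim follows,because $J(\tau+u)-J(\tau-u)\ne0$ on $A^-$.

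\medskip
\noindent{\it Step 2. The function $u$ is $C^1$ on a ball.} By Step 1 there is a
multi-index $\beta$ of least order such that $(\partial_x^\beta\Psi)(x,u(x))$ is not
identically zero on $A^+$. By \eqref{eq:psi}, $|\beta|\ge1$. Hence there are an
$x$-derivative $G$ of $\Psi$, an index $i$ and a ball $U\subset A^+$ with
\[
G(x,u(x))=0,\qquad G_{x_i}(x,u(x))\ne0\qquad\text{for }x\in U .
\]
We claim that $G_\tau(x,u(x))$ does not vanish identically in $U$. Suppose that it
does, and restrict $x$ to a short segment $I\subset U$ parallel to the $i$-th axis.
The implicit function theorem and the continuity of $u$ give a $C^1$ function
$\vartheta$ with $x_i=\vartheta(u(x))$ on $I$, and
$\vartheta'=-G_\tau/G_{x_i}=0$ on the interval $u(I)$. Then $x_i$ is constant on
$I$, which is absurd.

Shrinking $U$, we may thus assume that $G_\tau(x,u(x))\ne0$ in $U$. By the implicit
function theorem, $u\in C^1(U)$ and
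\begin{equation}\label{eq:grad}
\nabla u(x)=-\frac{\nabla_xG(x,u(x))}{G_\tau(x,u(x))}\ne0 .
\end{equation}
In particular $u(U)$ is a non-empty open interval.

\medskip
\noindent{\it Step 3. Conclusion.} Since $p-3>-1$, Fubini's theorem shows that
\[
\int_{A^-}\bigl(|\tau_0+u|^{p-3}+|\tau_0-u|^{p-3}\bigr)\,dy<\infty
\]
for almost every $\tau_0$. Choose $x_0\in U$ so that $\tau_0=u(x_0)$ is such a
number. For $a$ and $a_0\ne0$ in a bounded set,
\[
\bigl||a|^{p-2}-|a_0|^{p-2}\bigr|\le C|a-a_0|\bigl(1+|a_0|^{p-3}\bigr).
\]
Applying this under the integral that represents $G_\tau$, we find that near
$(x_0,\tau_0)$
\[
|G_\tau(x,\tau)-G_\tau(x_0,\tau_0)|\le C(|x-x_0|+|\tau-\tau_0|).
\]
As $\nabla_xG$ is $C^1$, formula \eqref{eq:grad} gives (b) at $x_0$.
\end{proof}

\subsection{Finite-dimensional families of weights}
In this subsection $m\in\N$ and $e_0\in L^\infty(\Omega)$ are fixed. For
$a=(a_0,a')\in\R\times\R^m$ and $u\in X$ put
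\[
g_a=\sum_{i=0}^ma_ie_i,\qquad
Y(u)=\Bigl(\frac1p\int e_i|u|^p\Bigr)_{i=0}^m\in\R^{m+1}.
\]
Let $\MM$ be the set of $(u,a)\in X\times\R^{m+1}$ with $u\ne0$, $a_0\ne0$ and
$\fpl u=g_aJ(u)$. We show that $z=a+\kappa Y(u)$ is a local coordinate on $\MM$ near
each $m$-coercive point.

\begin{lem}\label{lem:chart}
Let $(u^*,a^*)\in\MM$, and assume that $(u^*,g_{a^*})$ satisfies \eqref{eq:coer}
with constants $\rho,\kappa,c$. Define
\[
F_z(u)=g_{z-\kappa Y(u)}J(u),\qquad S_z(u)=u-\RR(F_z(u)),\qquad
z^*=a^*+\kappa Y(u^*).
\]
There are arbitrarily small open balls $\UU\subset X$ and $Z\subset\R^{m+1}$,
centered at $u^*$ and $z^*$, such that for each $z\in Z$ the map $S_z$ has exactly
one zero $u(z)$ in $\UU$. Its index is $1$. The map $z\mapsto u(z)$ is continuous
into $X$, bounded in $L^\infty(\Omega)$ and Lipschitz into $L^2(\Omega)$.
\end{lem}

\begin{proof}
Let $u,v\in X$ and $z$ be such that $\|u-u^*\|_\infty$, $\|v-u^*\|_\infty$ and
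$|z-z^*|$ are at most $\eta$. Put $w=u-v$ and
$\ell(w)=(\int e_iJ(u^*)w)_{i=0}^m$. Below, $o(1)$ tends to zero with $\eta$,
uniformly in $u,v,z$. Since $J$ is $C^1$, we have
\[
J(u)-J(v)=\bigl((p-1)|u^*|^{p-2}+o(1)\bigr)w
\]
pointwise, and $Y(u)-Y(v)=\ell(w)+o(1)\|w\|_2$. From
\[
F_z(u)-F_z(v)=g_{z-\kappa Y(u)}\bigl(J(u)-J(v)\bigr)-\kappa\,g_{Y(u)-Y(v)}J(v)
\]
we obtain
\[
\int(F_z(u)-F_z(v))w=(p-1)\int g_{a^*}|u^*|^{p-2}w^2-\kappa|\ell(w)|^2
+o(1)\|w\|_2^2 .
\]
On the other hand, \eqref{eq:mono} gives
$\DD(u,v)\ge\frac12\EE_{u^*,\rho}(w)+o(1)\|w\|_2^2$. By \eqref{eq:coer}, we can fix
$\eta$ so small that
\begin{equation}\label{eq:key}
\int(F_z(u)-F_z(v))w\le\DD(u,v)-\frac c2\|w\|_2^2 .
\end{equation}

For $\theta\in[0,1]$ consider the equation
\begin{equation}\label{eq:hom}
u=\RR\bigl(\theta F_z(u)+(1-\theta)F_{z^*}(u^*)\bigr).
\end{equation}
Its solutions with $(u,z)$ near $(u^*,z^*)$ in $X\times\R^{m+1}$ are uniformly
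bounded, by Lemma \ref{lem:linf}(i). As such pairs tend to $(u^*,z^*)$, the argument
of $\RR$ tends to $F_{z^*}(u^*)$ in $L^{q_0}$, uniformly in $\theta$. By Lemma
\ref{lem:linf}(ii), if $\UU$ and $Z$ are small, then every solution with
$u\in\overline\UU$ and $z\in Z$ satisfies $\|u-u^*\|_\infty\le\eta$.

Take $z=z^*$ and let $u\in\overline\UU$ solve \eqref{eq:hom}. Then
\[
\DD(u,u^*)=\theta\int\bigl(F_{z^*}(u)-F_{z^*}(u^*)\bigr)(u-u^*),
\]
and \eqref{eq:key} gives
$(1-\theta)\DD(u,u^*)+\theta\frac c2\|u-u^*\|_2^2\le0$. Hence $u=u^*$. So $S_{z^*}$
is admissibly homotopic to $u\mapsto u-u^*$, and $\deg(S_{z^*},\UU,0)=1$. After
shrinking $Z$, we have $\deg(S_z,\UU,0)=1$ for all $z\in Z$. In particular $S_z$ has
a zero in $\UU$.

Let $u,v\in\UU$ be zeros of $S_z$ and $S_{\tilde z}$, and let $w=u-v$. By
\eqref{eq:key},
\begin{align*}
\DD(u,v)&=\int(F_z(u)-F_z(v))w+\int g_{z-\tilde z}J(v)w\\
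&\le\DD(u,v)-\frac c2\|w\|_2^2+C|z-\tilde z|\,\|w\|_2 .
\end{align*}
Thus $\|w\|_2\le C|z-\tilde z|$. This gives uniqueness, the value of the index and
the Lipschitz bound. Continuity in $X$ follows from $u(z)=\RR(F_z(u(z)))$.
\end{proof}

Put $a(z)=z-\kappa Y(u(z))$. We take $\UU$ and $Z$ so small that $\|u(z)\|$ and
$|a_0(z)|$ are bounded away from zero. Then $z\mapsto(u(z),a(z))$ is a homeomorphism
of $Z$ onto the open subset
\[
\{(u,a)\in\MM:u\in\UU,\ a+\kappa Y(u)\in Z\}
\]
of $\MM$. We call it a \emph{chart}. The functions $Y(u(z))$, $a(z)$ and
$\|u(z)\|^p=p\,a(z)\cdot Y(u(z))$ are Lipschitz. Hence so is
\[
\Pi\colon Z\to\R^{m+1},\qquad \Pi(z)=\Bigl(\frac{a'(z)}{a_0(z)},\ \|u(z)\|\Bigr).
\]

For $t\in\R^m$ write $h^t=e_0+\sum_{i=1}^mt_ie_i$, so that
$\lambda h^t=g_{\lambda(1,t)}$. Let $\Sigma^m(h)$ be the set of
$(\lambda,u)\in\Sigma(h)$ for which $(u,\lambda h)$ is $m$-coercive.

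\begin{pro}\label{pro:slice}
For Lebesgue almost every $t\in\R^m$ the following hold.
\begin{enumerate}[\rm(i)]
\item Every point of $\Sigma^m(h^t)$ is isolated in $\Sigma(h^t)$.
\item If $(\lambda,u),(\lambda,v)\in\Sigma^m(h^t)$, then
$\int e_i|u|^p=\int e_i|v|^p$ for $1\le i\le m$.
\item Let $(\lambda,u)\in\Sigma^m(h^t)$ and $\lambda_-<\lambda<\lambda_+$. If
$(\lambda,\pm u)$ are the only points of $\Sigma(h^t)$ in
$[\lambda_-,\lambda_+]\times X$, then $|d(\lambda_+,h^t)-d(\lambda_-,h^t)|=2$.
\end{enumerate}
\end{pro}

\begin{proof}
By separability, countably many charts cover the $m$-coercive points of $\MM$. In
each chart, the points where $\Pi$ is not differentiable form a null set by
Rademacher's theorem, and their image under the Lipschitz map $\Pi$ is null. By the
area formula, the image of $\{\det D\Pi=0\}$ is null too. Let $\mathcal N$ be the
union of all these images. By Fubini's theorem, for almost every $t$ there is
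$\nu>0$ with $(t,\nu)\notin\mathcal N$. Fix such $t$ and $\nu$.

\medskip
\noindent{\it Step 1. Proof of} (i). Let $(\lambda,u)\in\Sigma^m(h^t)$. The point
$(\nu u,\lambda(1,t))$ lies in one of our charts. Its coordinate $z^0$ satisfies
$\Pi(z^0)=(t,\nu)$, so $D\Pi(z^0)$ exists and is invertible. Thus
\[
|z-z^0|\le C|\Pi(z)-\Pi(z^0)|\quad\text{for $z$ near }z^0 .
\]
Let $(\tilde\lambda,\tilde u)\in\Sigma(h^{\tilde t})$, with
$(\tilde t,\tilde\lambda,\tilde u)$ close to $(t,\lambda,u)$. Then
$(\nu\tilde u,\tilde\lambda(1,\tilde t))$ has a coordinate $\tilde z$ close to $z^0$,
and $\Pi(\tilde z)=(\tilde t,\nu)$. Therefore
\begin{equation}\label{eq:calm}
|\tilde\lambda-\lambda|+\|\tilde u-u\|_2\le C|\tilde t-t| .
\end{equation}
The case $\tilde t=t$ is (i).

\medskip
\noindent{\it Step 2. Proof of} (ii). In the situation of \eqref{eq:calm}, put
$g=\lambda h^t$ and $\tilde g=\tilde\lambda h^{\tilde t}$. Convexity of
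$\|\cdot\|^p$, Taylor's formula and \eqref{eq:norm} give
\begin{align*}
0=\|\tilde u\|^p-\|u\|^p&\ge p\int gJ(u)(\tilde u-u)\\
&=\int g(|\tilde u|^p-|u|^p)+O(\|\tilde u-u\|_2^2)\\
&=\int(g-\tilde g)|\tilde u|^p+O(\|\tilde u-u\|_2^2).
\end{align*}
The same inequality holds with the two solutions interchanged. By \eqref{eq:calm},
the two inequalities imply $\int(\tilde g-g)|u|^p=O(|\tilde t-t|^2)$. Using
\eqref{eq:norm} and \eqref{eq:calm} again, we get
\begin{equation}\label{eq:had}
\tilde\lambda-\lambda=-\lambda^2\sum_{i=1}^m(\tilde t_i-t_i)\int e_i|u|^p
+O(|\tilde t-t|^2).
\end{equation}

Fix, independently of $t$, a countable family of closed balls of $\R\times X$ whose
interiors form a base. For balls $U,V$ of this family, let $C_{U,V}$ be the set of
$\tilde t\in\R^m$ such that $\Sigma(h^{\tilde t})$ has a point in $U$ and a point in
$V$ with the same eigenvalue. By Lemma \ref{lem:comp} it is closed. Discarding
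another null set, we may assume that $t$ is a Lebesgue density point of every
$C_{U,V}$ that contains it.

Let $(\lambda,u),(\lambda,v)\in\Sigma^m(h^t)$. By (i), choose $U$ and $V$ that meet
$\Sigma(h^t)$ exactly in $(\lambda,u)$ and in $(\lambda,v)$. As $\tilde t\to t$ in
$C_{U,V}$, the two points in the definition of $C_{U,V}$ converge to $(\lambda,u)$
and $(\lambda,v)$, by Lemma \ref{lem:comp}. Apply \eqref{eq:had} to both and
subtract. With $b_i=\int e_i(|u|^p-|v|^p)$ we obtain
\[
b\cdot(\tilde t-t)=O(|\tilde t-t|^2)\quad\text{as }\tilde t\to t\text{ in }C_{U,V}.
\]
If $b\ne0$, this forces $C_{U,V}$ to have density zero at $t$. Hence $b=0$.

\medskip
\noindent{\it Step 3. Proof of} (iii). Let
\[
\Gamma(v,\mu)=\bigl(v-\RR(\mu h^tJ(v)),\ \|v\|-\nu\bigr).
\]
This map commutes with the linear involution $(v,\mu)\mapsto(-v,\mu)$, so it has the
same index $\iota$ at its two zeros $(\pm\nu u,\lambda)$. By Lemma \ref{lem:ize},
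\[
d(\lambda_-,h^t)-d(\lambda_+,h^t)=2\iota .
\]
We must show that $|\iota|=1$. Consider, with $\tau\in\R^m$,
\[
\widetilde\Gamma(v,\tau,\mu)=
\bigl(v-\RR(\mu h^\tau J(v)),\ \tau-t,\ \|v\|-\nu\bigr).
\]
Deforming $h^\tau$ linearly to $h^t$ does not change its zeros. So its index at
$(\nu u,t,\lambda)$ is $\iota$.

Let $z^0$ and the chart be as in Step 1. We change variables by
$z=\mu(1,\tau)+\kappa Y(v)$. Since $\lambda\ne0$, the map
$(v,\tau,\mu)\mapsto(v,z)$ is a local homeomorphism. It and its inverse differ from
the identity by maps with finite-dimensional range. By the composition formula, it
changes the index at most by a sign. In the new variables $\widetilde\Gamma$ has the
form
\[
\bigl(S_z(v),P(v,z)\bigr),\qquad\text{where}\quad P(u(z),z)=\Pi(z)-\Pi(z^0).
\]
We perform in turn the homotopies
\[
\bigl(S_z(v),\,P((1-\theta)v+\theta u(z),z)\bigr)\quad\text{and}\quad
\bigl(S_{(1-\theta)z+\theta z^0}(v),\,\Pi(z)-\Pi(z^0)\bigr).
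\]
In a fixed small neighborhood of $(u(z^0),z^0)$, both have only this point as a
zero, for every $\theta\in[0,1]$. The final map is the Cartesian product of
$S_{z^0}$ and $\Pi-\Pi(z^0)$. By Lemma \ref{lem:chart}, its index is
$\operatorname{sign}\det D\Pi(z^0)=\pm1$.
\end{proof}

\subsection{Global properties}
We now pass from finitely many parameters to the whole series.

\begin{proof}[Proof of Theorem \ref{teo:main}]
For a compact interval $I$, let $\Sigma_I(h)=\Sigma(h)\cap(I\times X)$. Fix
$\Lambda\in\N$ and $I=[-\Lambda,\Lambda]$, and set
\[
A_m=\{t\in[-1,1]^\N:\Sigma_I(h_t)\subset\Sigma^m(h_t)\}.
\]
These sets increase with $m$. They are open, by Lemma \ref{lem:comp} and the
openness of $m$-coercivity. If $h_t$ is rough, then by Proposition \ref{pro:coer}
the compact set $\Sigma_I(h_t)$ is covered by the increasing, relatively open sets
$\Sigma^m(h_t)$. So $t\in A_m$ for all large $m$.

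Let $G_m$ be the set of $t\in[-1,1]^\N$ with the following three properties.
\begin{enumerate}[(1)]
\item $\Sigma_I(h_t)$ is finite.
\item If $(\lambda,u),(\lambda,v)\in\Sigma_I(h_t)$, then
$\int e_i|u|^p=\int e_i|v|^p$ for $1\le i\le m$.
\item If $\lambda_-<\lambda_+$ are rational points of $I\setminus\sigma(h_t)$ and
$\Sigma_{[\lambda_-,\lambda_+]}(h_t)$ has exactly two elements, then
$|d(\lambda_+,h_t)-d(\lambda_-,h_t)|=2$.
\end{enumerate}
The set $G_m$ is Borel. Indeed, for each compact interval $I'$ the set
$\{(t,\lambda,u):(\lambda,u)\in\Sigma_{I'}(h_t)\}$ is compact. Hence the set of $t$
for which $\Sigma_{I'}(h_t)$ has at least $k$ points is $\sigma$-compact, and so is
the set where (2) fails. Also, $t\mapsto d(\lambda,h_t)$ is locally constant on the
open set where it is defined.

Fix $(t_i)_{i>m}$ and apply Proposition \ref{pro:slice} with
$e_0=h_0+\sum_{i>m}t_ie_i$. Since a compact set of isolated points is finite, the
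corresponding section of $A_m\setminus G_m$ is null. By Fubini's theorem,
$\PP(A_m\setminus G_m)=0$.

In view of Lemma \ref{lem:rough}, for almost every $t$ the weight $h_t$ is rough
and, for every $\Lambda$, the point $t$ belongs to $G_m$ for all large $m$. Take such
a $t$. Property (1) gives (G1). If $(\lambda,u)$ and $(\lambda,v)$ belong to
$\Sigma(h_t)$, then by (2) the function $|u|^p-|v|^p$ is orthogonal to every $e_i$.
Hence $|u|=|v|$, and Proposition \ref{pro:mod} gives $v=\pm u$. This is (G2).
Finally, (G3) follows from (G1), (G2) and (3).
\end{proof}

\section{Bifurcation}\label{sec:bif}

Assume (F1)--(F3). For $\theta\in[0,1]$ put
\[
T_\theta(\lambda,u)=\RR\bigl(\lambda hJ(u)+\theta f(\cdot,u,\lambda)\bigr).
\]
By the compact embedding of $X$ in $L^q(\Omega)$, this map is completely continuous
in $(\theta,\lambda,u)$. The weak solutions of \eqref{eq:bif} are the solutions of
$u=T_1(\lambda,u)$. The next lemma follows the argument of \cite{DQ,dPM}.

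\begin{lem}\label{lem:index}
Let $h\in L^\infty(\Omega)$ and $\lambda\notin\sigma(h)$. Then
$(\lambda,0)\notin\mathcal S$, and the index of $I-T_1(\lambda,\cdot)$ at $0$ is
$d(\lambda,h)$.
\end{lem}

\begin{proof}
Both claims follow if we exclude sequences $u_k=T_{\theta_k}(\lambda_k,u_k)\ne0$
with $\lambda_k\to\lambda$ and $u_k\to0$. By (F2) and (F3), for every
$\varepsilon>0$,
\[
|f(x,\tau,\lambda_k)|\le\varepsilon|\tau|^{p-1}+C_\varepsilon|\tau|^{q-1}.
\]
So $\|f(\cdot,u_k,\lambda_k)\|_{X^*}=o(\|u_k\|^{p-1})$. The functions
$v_k=u_k/\|u_k\|$ then satisfy $v_k=\RR(\lambda_khJ(v_k)+o(1))$, with $o(1)\to0$ in
$X^*$. A subsequence converges in $L^p$, and hence in $X$. Its limit $v$ satisfies
$(\lambda,v)\in\Sigma(h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:bif}]
By Lemma \ref{lem:index}, $(\lambda,0)\in\mathcal S$ implies $\lambda\in\sigma(h)$.
Conversely, let $\lambda\in\sigma(h)$. By (G1) there are
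$\lambda_-<\lambda<\lambda_+$ such that $\lambda$ is the only eigenvalue in
$[\lambda_-,\lambda_+]$. By (G3) and Lemma \ref{lem:index}, Theorem \ref{teo:rab}
applies to $T_1$. Let $\mathcal C'$ be the component of $\mathcal S\cup L$ that it
provides.

Since $\mathcal C'\ne L$, the closed sets $\mathcal S$ and $L$ must meet, and they
can meet only at $(\lambda,0)$. The map that fixes $\mathcal S$ and sends $L$ to
$(\lambda,0)$ is therefore continuous. It takes $\mathcal C'$ onto a connected
subset of $\mathcal S$ that contains $(\lambda,0)$, and this subset is unbounded or
contains a point $(\mu,0)$ with $\mu\ne\lambda$. In the second case
$\mu\in\sigma(h)$, by Lemma \ref{lem:index}.
\end{proof}

The stability of the degree yields a statement in the sense of category.

\begin{co}\label{co:baire}
For every $h$ in a dense $G_\delta$ subset of $C(\overline\Omega)$, the set
$\sigma(h)$ has Hausdorff dimension zero, and $(\lambda,0)\in\mathcal S$ for every
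$\lambda\in\sigma(h)$ and every $f$ satisfying {\rm(F1)--(F3)}.
\end{co}

\begin{proof}
Let $O_k$ be the set of $h$ for which $\sigma(h)\cap[-k,k]$ is covered by finitely
many intervals $(a_i,b_i)$ with
\[
a_i,b_i\notin\sigma(h),\qquad d(a_i,h)\ne d(b_i,h),\qquad
\sum_i(b_i-a_i)^{1/k}<1/k .
\]
This set is open by Lemma \ref{lem:comp}, and dense by Theorem \ref{teo:main}. If
$h\in\bigcap_kO_k$, the last condition shows that $\sigma(h)$ has dimension zero. By
Lemma \ref{lem:index} and Theorem \ref{teo:rab}, each segment
$(a_i,b_i)\times\{0\}$ meets $\mathcal S$. Since $\mathcal S$ is closed, it contains
$\sigma(h)\times\{0\}$.
\end{proof}

\section{Existence of a non-trivial solution}\label{sec:app}

Let $h$ satisfy (G1)--(G3), and for $\lambda\notin\sigma(h)$ let $N(\lambda)$ be the
number of eigenvalues between $0$ and $\lambda$. Since $d(0,h)=1$, property (G3)
gives
\begin{equation}\label{eq:mod4}
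d(\lambda,h)\equiv(-1)^{N(\lambda)}\pmod 4 .
\end{equation}
Thus the Leray--Schauder formula of the linear theory survives modulo $4$. This is
all that the application requires.

\begin{proof}[Proof of Theorem \ref{teo:app}]
Let $T(u)=\RR(h\varphi(u))$. The function
$f=h(x)(\varphi(\tau)-\lambda_0J(\tau))$ satisfies (F1)--(F3). By Lemma
\ref{lem:index}, the degree of $I-T$ on small balls centered at $0$ is
$d(\lambda_0,h)$.

For large balls, consider the homotopy
\[
u=\RR\bigl(\lambda_\infty hJ(u)+\theta h(\varphi(u)-\lambda_\infty J(u))\bigr),
\qquad\theta\in[0,1].
\]
For every $\varepsilon>0$ we have
$|\varphi(\tau)-\lambda_\infty J(\tau)|\le\varepsilon|\tau|^{p-1}+C_\varepsilon$. If
there were solutions with $\|u_k\|\to\infty$, the normalization used in Lemma
\ref{lem:index} would give an eigenfunction with eigenvalue $\lambda_\infty$. So the
solutions are bounded, and the degree of $I-T$ on large balls is
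$d(\lambda_\infty,h)$.

The numbers $N(\lambda_0)$ and $N(\lambda_\infty)$ have opposite parity, so the two
degrees differ by \eqref{eq:mod4}. Hence $T$ has a non-zero fixed point.
\end{proof}

\end{document}
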